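\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{A Finitely Generated Torsion-Free Simple Amenable Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an infinite, finitely generated, amenable group which is torsion-free and simple. In fact, there is a constant $C$ such that every element is a product of at most $C$ conjugates of any given non-trivial element and its inverse. The group is a limit of fundamental groups of flat manifolds. The proof uses subgroups of wreath products, Jordan's theorem on primitive permutation groups, and a tower of solvable covers of a cube complex.
\end{abstract}

\section{Introduction}
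The {\em conjugacy growth function} of a finitely generated group records how many conjugacy classes contain an element of length at most $n$. Guba and Sapir \cite{GS} conjectured that for amenable groups it behaves like the ordinary growth function, and in particular that it is polynomial only for virtually nilpotent groups. This was confirmed for virtually polycyclic groups by Hull \cite{Hu} and for virtually solvable groups by Breuillard and de Cornulier \cite{BC}. Without amenability it fails as badly as possible, since Osin \cite{O} constructed infinite finitely generated groups with only two conjugacy classes.

How close can an amenable group come to Osin's examples? An infinite group with two conjugacy classes is torsion-free and simple. To our knowledge, it was not known whether a non-trivial finitely generated amenable group can have even these two properties. We show that it can, and that the group can be covered by boundedly many products from any one non-trivial conjugacy class and its inverse.

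\begin{theorem}\label{main}
There exist an infinite, finitely generated, torsion-free, amenable group $G$ and a constant $C$ such that, for every $g\in G\setminus\{1\}$, every element of $G$ is a product of at most $C$ conjugates of $g^{\pm1}$. In particular, $G$ is simple. Furthermore, $G$ is a limit of torsion-free virtually abelian groups in the space of marked groups.
\end{theorem}

We do not obtain an amenable group with two conjugacy classes, and no infinite limit of residually finite groups can be one. Indeed, such a group would contain $g\ne1$ and $s$ with $g^{g^s}=g^2$, and this relation forces $g=1$ in a finite group \cite{Ba}.

The first infinite finitely generated simple amenable groups were found by Juschenko and Monod \cite{JM}, using work of Matui \cite{Mat}. Further examples were given by Nekrashevych \cite{N} and by Kionke and Schesler \cite{KS}. All of these groups have torsion. A finitely presented simple amenable group was recently announced in \cite{OAI}. On the torsion-free side, Grigorchuk, Kravchenko and Olshanskii \cite{GKO} constructed torsion-free amenable groups with no non-trivial finite-dimensional unitary representations.

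Our group is the limit of a sequence of torsion-free, perfect, virtually metabelian groups. To pass from one term to the next, we first make a given finite set of relations hold in a large alternating group. We then remove the torsion by passing to an extension with {\em solvable} kernel, in which the same relations hold. A perfect group of this form is normally generated by every element outside the kernel, and this gives simplicity in the limit.

Several ingredients have precedents. Producing alternating quotients by rewiring a coset diagram and applying a theorem of Jordan goes back to Higman and Conder \cite{Co}. Cohomological methods for finding torsion-free amenable quotients are due to Linnell and Schick \cite{LS}, and were applied to virtually special groups by Schreve \cite{Sc}. The new point for us is that the kernel is solvable, so that no unwanted simple quotients appear. Our maps to Salvetti complexes follow Haglund and Wise \cite{HW}, and our tower of covers is of the kind introduced by Agol \cite{A}. Making a limit amenable by retaining F\o lner sets is standard; compare \cite{OOS}.

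\section{Proofs}
We first describe the groups in our sequence. The base group of $\Z^r\wr\Delta$ is free abelian on the elements $a_{i,x}=xa_ix^{-1}$, where $1\le i\le r$ and $x\in\Delta$. Write $g\in\Z^r\wr\Delta$ as an element of the base group times $\bar g\in\Delta$, and for $e\in\Delta$ let $c(e,g)\in\Z^r$ be the vector of exponents of $a_{1,e^{-1}},\dots,a_{r,e^{-1}}$. Then, for $v$ in the base group,
\begin{equation}\label{cocycle}
c(e,gh)=c(e,g)+c(e\bar g,h),\qquad c(e,g^{-1}vg)=c(e\bar g^{-1},v).
\end{equation}
If $T\lhd\Delta$, summing over cosets gives a homomorphism $\Z^r\wr\Delta\to\Z^r\wr(\Delta/T)$.

Let $\Delta$ be an infinite finitely generated group with a free abelian normal subgroup $T$ of finite index. We call a finitely generated perfect subgroup $G\le\Z^r\wr\Delta$ {\em admissible} if
\begin{enumerate}
\item[(A1)] the map $G\to\Delta$ is onto and its kernel $V$ is non-trivial;
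\item[(A2)] the image $B$ of $G$ in $\Z^r\wr(\Delta/T)$ is torsion-free, and the kernel of $G\to B$ is contained in $V$.
\end{enumerate}
Such a group is torsion-free and virtually metabelian. Since $\Delta$ is perfect, it is not virtually cyclic, so $T$ has rank at least $2$. Let $T^n$ be the subgroup of $n$th powers and $B_n$ the image of $G$ in $\Z^r\wr(\Delta/T^n)$. The kernel of $B_n\to B$ lies in the base group, so $B_n$ is torsion-free. Each non-trivial element of $G$ survives in $B_n$ for all large $n$. Thus $G$ is a limit of torsion-free virtually abelian groups.

\begin{lemma}\label{start}
Admissible groups exist.
\end{lemma}
\begin{proof}
Let $T=\{x\in\Z^5:\sum x_i=0\}$ and $\Delta=T\rtimes\Alt(5)$, which is perfect. Write $\Delta=F/R$ with $F$ free of finite rank $r$, and let $R_0$ be the preimage of $T$. The Magnus embedding \cite{Mag} realizes $H=F/[R,R]$ in $\Z^r\wr\Delta$, and the image of $H$ in $\Z^r\wr(\Delta/T)$ is $F/[R_0,R_0]$. The latter group is torsion-free \cite{Hi}, and $[R_0,R_0]\le R$. So (A2) holds for $G=[H,H]$.

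As $\Delta$ is perfect, $[G,G]$ maps onto $\Delta$. Hence $H/[G,G]$ is a quotient of the abelian group $R/[R,R]$, and $G$ is perfect. It is finitely generated because $V$ is a submodule of $(\Z\Delta)^r$ and $\Z\Delta$ is Noetherian. Finally $V\ne1$, since $\Delta$ has torsion and $G$ does not.
\end{proof}

\begin{lemma}\label{faithful}
The embedding of an admissible group $G$ can be modified, without changing the set of $g\in G$ for which $\bar g$ centralizes $T$, so that in addition
\begin{enumerate}
\item[{\rm (A3)}] for each $f\in\Delta\setminus\{1\}$ there is $v\in V$ with $c(f,v)\ne c(1,v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ be the kernel of the conjugation action of $\Delta$ on $V$. It preserves the support of each element of $V$, so it is finite. Hence it meets $T$ trivially and centralizes it. The map $G\to\Z^r\wr(\Delta/\Phi)$ is injective on $V$, so its kernel is finite and therefore trivial.

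To check (A2) for this embedding and $T\Phi/\Phi\cong T$, it suffices to show that any $g\in G$ which is trivial in $\Z^r\wr(\Delta/T\Phi)$ is trivial in $B$. The image of $h=g^{|\Phi|}$ in $B$ is an element $\lambda$ of the base group whose sum over each $\Phi$-orbit is zero. For $f\in\Phi$, the commutator of $h$ with a lift of $f$ lies in $V$, so $f\lambda-\lambda$ is $\Phi$-invariant. Its orbit sums are zero, so it vanishes. Thus $\lambda$ is $\Phi$-invariant, and $\lambda=0$. Since $B$ is torsion-free, $g$ is trivial in $B$.

We may now assume that $\Phi=1$. Let $\Psi$ be the set of $f\in\Delta$ with $c(f,v)=c(1,v)$ for all $v\in V$. By (\ref{cocycle}), this means that $c(fe,v)=c(e,v)$ for all $e$ and $v$. So $\Psi$ is a finite subgroup, and its normal core lies in $\Phi$. Choose finitely many $x\in\Delta$ such that the groups $x^{-1}\Psi x$ intersect trivially, and adjoin the cocycles $(e,g)\mapsto c(xe,g)$ to $c$ as new coordinates. This increases $r$, does not change the kernel of $G\to B$, and gives (A3).
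\end{proof}

Next we set up the tool which removes torsion. Consider a compact connected cube complex $X$ whose edges are oriented and colored, so that opposite sides of a square have the same direction and color, and adjacent sides have different colors. Two colors {\em cross} if they occur in a common square. A hyperplane $W$ is a cube complex of the same kind, and pushing it to the initial ends of its dual edges gives a map $W\to X$.

Let $A_W$ be the right-angled Artin group generated by the colors of the edges of $W$, in which two generators commute when they cross in $X$. Let $\Sigma_W$ be its Salvetti complex. Collapsing all edges of other colors defines a map $X\to\Sigma_W$. Given an integer $N\ge2$, we call $X$ {\em $N$-tame} if, for every hyperplane $W$, the composition $W\to X\to\Sigma_W$ is a covering and $\pi_1W$ contains $[A_W,A_W]A_W^N$. For example, a Salvetti complex colored by its generators is $N$-tame.

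Put $X_0=X$. Given $X_j$, let $K_j=\pi_1X_j$. Algebraic intersection numbers define a homomorphism $h_j$ from $K_j$ to the free abelian group on the hyperplanes of $X_j$. Let $X_{j+1}$ be the cover corresponding to the kernel of $h_j$ modulo $N$. Automorphisms preserving the edge orientations lift at each step. So $X_j\to X$ is a regular cover, with finite solvable deck group.

\begin{lemma}\label{acyclic}
If $X$ is $N$-tame and $p$ is a prime dividing $N$, then $\varinjlim_j H^i(X_j;\Z/p)=0$ for all $i\ge1$.
\end{lemma}
\begin{proof}
The tower is natural for cubical maps which collapse some edges and preserve the orientation of the others. This is because such a map pulls the cocycle dual to a hyperplane back to a sum of such cocycles.

Let $W$ be a hyperplane of $X$ and $\Sigma=\Sigma_W$. Choose a base point in $W$, and let $W_j$ be the corresponding hyperplane of $X_j$. Every hyperplane of $X_j$ over $W$ is a deck translate of $W_j$. By tameness, $\Sigma_1$ covers $W$. Naturality, applied to $\Sigma_1\to W\to X$ and to $X\to\Sigma$, gives color-preserving coverings
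\begin{equation}\label{inter}
\Sigma_{j+1}\to W_j\to\Sigma_j,
\end{equation}
where the second map factors through $X_j$.

For a set $J$ of colors, a superscript $J$ denotes the subcomplex consisting of all vertices and all cubes whose colors lie in $J$. We prove that $\varinjlim H^i(X_j^J)=0$ for all $J$ and $i\ge1$, with coefficients in $\Z/p$. We use induction on $\dim X$ and then on $|J|$, the cases $\dim X=0$ and $J=\emptyset$ being trivial. Let $v\in J$, and let $\mathcal W_j$ be the disjoint union of the hyperplanes of $X_j$ dual to edges of color $v$. The cubes of $X_j^J$ which involve $v$ correspond to the cubes of $\mathcal W_j^J$. So there are exact sequences, natural in $j$,
\[
H^{i-1}(\mathcal W_j^J)\stackrel{\delta}{\longrightarrow} H^i(X_j^J)\longrightarrow H^i(X_j^{J\setminus\{v\}}).
\]
It suffices to show that $\delta$ vanishes in the limit.

Suppose $i\ge2$, and fix $j$. Since $\dim\Sigma<\dim X$, the map $H^{i-1}(\Sigma_{j+1}^J)\to H^{i-1}(\Sigma_k^J)$ is zero for large $k$. By (\ref{inter}), so is $H^{i-1}(W_j^J)\to H^{i-1}(W_k^J)$. There are finitely many $W$, so $\varinjlim H^{i-1}(\mathcal W_j^J)=0$.

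Suppose $i=1$, and let $f\in H^0(\mathcal W_j^J)$. Regard $f$ as a function on the edges of color $v$. Extended by zero, it is a cocycle representing $\delta f$. Consider two edges of color $v$ in $X_{j+1}$ which lie in the same component of $X_{j+1}^J$ and are dual to the same hyperplane, which we may take to be $W_{j+1}$. Join their initial vertices by a path in $X_{j+1}^J$. The image of this path under $X_{j+1}\to\Sigma_{j+1}\to W_j$ is a path in $W_j^J$ joining the vertices which correspond to the projections of the two edges. So the pullback of $f$ takes the same value on both edges. Thus, on each component of $X_{j+1}^J$, it agrees with a linear combination of hyperplane cocycles of $X_{j+1}$. These become coboundaries modulo $p$ in $X_{j+2}$, so $\delta f$ vanishes in $H^1(X_{j+2}^J)$.
\end{proof}

\begin{lemma}\label{torsionfree}
Let $X$ be $N$-tame, and let $P_1$ act freely on its universal cover by automorphisms preserving the edge orientations. Suppose $P_1$ contains $K=\pi_1X$ as a normal subgroup of index dividing $N$. Put $L_j=\ker h_j$. Then $P_1/L_m$ is torsion-free for some $m$.
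\end{lemma}
\begin{proof}
The groups $K_j$ and $L_j$ are normal in $P_1$, and $L_{j+1}\le L_j\le K_{j+1}$. Suppose $g\in K$ has a positive power in $L_m$. If $j\le m$ and $g\in K_j$, then $h_j(g)=0$, so $g\in L_j\le K_{j+1}$. By induction $g\in L_m$. Thus $K/L_m$ is torsion-free.

If the lemma fails, each finite group $P_1/K_j$ therefore has an element of prime order outside $K/K_j$. By K\"onig's lemma we can choose such elements $q_j$ compatibly. They have the same order $p$, which divides $N$, and $\langle q_j\rangle$ acts freely on $X_j$. Take the direct limit of the Cartan--Leray spectral sequences
\[
H^a(\Z/p;H^b(X_j;\Z/p))\Longrightarrow H^{a+b}(\langle q_j\rangle\backslash X_j;\Z/p).
\]
By Lemma \ref{acyclic}, we get $\varinjlim H^a(\langle q_j\rangle\backslash X_j;\Z/p)\cong H^a(\Z/p;\Z/p)\ne0$ for all $a$. This is impossible for $a>\dim X$.
\end{proof}

We will also use three results on finite groups. They are due to Jordan (see \cite[Theorem 3.3D]{DM}), Liebeck and Shalev \cite{LSh}, and Nikolov and Segal \cite[Section 1]{NS}, respectively. Only the first is needed for simplicity; the others provide the constant $C$.

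\begin{theorem}\label{finite}
\begin{enumerate}
\item[{\rm (a)}] For each $k$, a primitive permutation group of sufficiently large finite degree which has a non-trivial element moving at most $k$ points contains the alternating group.
\item[{\rm (b)}] There is a constant $c_0$ such that, if $\mathcal C$ is a non-trivial conjugacy class of a non-abelian finite simple group $H$, then $\mathcal C^k=H$ for all $k\ge c_0\log|H|/\log|\mathcal C|$.
\item[{\rm (c)}] Let $H$ be a $d$-generator finite perfect group and $H_0$ a solvable normal subgroup. If $y_1,\dots,y_d$ generate $H$ modulo $H_0$, then every element of $[H_0,H]$ is a product of commutators $[x,y_i^{\pm1}]$ with $x\in H_0$, the number of which is bounded in terms of $d$.
\end{enumerate}
\end{theorem}

The next lemma is the inductive step. From now on $S$ is a finite set and $F$ is the free group on $S$.

\begin{lemma}\label{step}
Let $G$ be an admissible quotient of $F$, and let $E\subset F$ be finite. Then $F$ has an admissible quotient $G'$, with associated groups $\Delta'$ and $T'$, such that the following hold for all $w\in E$.
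\begin{enumerate}
\item[{\rm (i)}] If $w=1$ in $G$, then $w=1$ in $G'$.
\item[{\rm (ii)}] If $w\ne1$ in $G$, then $w$ normally generates $G'$, and its image in $\Delta'$ does not centralize $T'$.
\item[{\rm (iii)}] If the image of $w$ in $\Delta$ does not centralize $T$, then every element of $G'$ is a product of at most $C$ conjugates of $w^{\pm1}$, where $C$ depends only on $|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume (A3). Enlarge $E$ so that, for each $s\in S$, it contains a relation of $G$ lying in $s[F,F]$. Give $\Delta$ and its quotients the left-invariant word metrics defined by $S$.

\medskip\noindent{\em Step 1: a virtually right-angled Artin group.}
Write each $s\in S$ as a product of elements of $\Delta$ and letters $a_i^{\pm1}$. The group $\Z^r\wr\Delta$ is obtained from the free product of $\Delta$ and the free group on the $a_i$ by imposing the relations $[a_i,xa_jx^{-1}]=1$. Fix $R$ such that the words of $E$ which are trivial in $G$ follow from those relations with $|x|\le R$.

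Let $n$ be a large prime, to be chosen last, and put $\Omega=\Delta/T^n$. We identify short elements of $\Delta$ with their images in $\Omega$. Let $A$ be the right-angled Artin group on generators $a_{i,x}$, $1\le i\le r$, $x\in\Omega$, in which $a_{i,x}$ and $a_{j,y}$ commute when $|x^{-1}y|\le R$. Let $P=A\rtimes\Omega$ and $a_i=a_{i,1}$. Our expressions for the generators define a homomorphism $F\to P$, which kills the words of $E$ that are trivial in $G$. In particular, its image $\Gamma$ is perfect.

\medskip\noindent{\em Step 2: an alternating quotient of $\Gamma$.}
By (A1) and (\ref{cocycle}), there is $\beta\in V$ with $b=c(1,\beta)\ne0$. Let $Y=\{f\in\Delta:c(f,\beta)\ne0\}$. For $f\in Y\setminus\{1\}$, choose $v_f\in V$ with $c(f,v_f)\ne c(1,v_f)$. Fix a prime $\ell>|\Delta/T|+\operatorname{rank}T$ which also exceeds twice the absolute value of every coordinate of every $c(e,v)$, where $v$ is $\beta$, some $v_f$, or an element of $V$ represented by a word of $E$.

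Let $M$ be a large constant, chosen after all other data in this step but before $n$. ``Bounded'' will mean bounded independently of $M$ and $n$. We claim that there are points $u_z\in\Omega$, indexed by $z\in(\Z/\ell)^r$, such that
\begin{enumerate}
\item[(U1)] the $u_z$ are at distance more than $M$ from each other;
\item[(U2)] for distinct $z_1,z_2,z_3$ and $f\in Y$, the point $u_{z_2}fu_{z_1}^{-1}u_{z_3}$ is at distance more than $M$ from every $u_z$;
\item[(U3)] the elements $u_{jb}u_0^{-1}$, $0<j<\ell$, generate $\Omega$.
\end{enumerate}
Choose the $u_z$ independently and uniformly. Some variable occurs exactly once in $u_z^{-1}u_{z_2}fu_{z_1}^{-1}u_{z_3}$, so this element is uniformly distributed. Hence (U2), and similarly (U1), holds with probability tending to $1$ as $n\to\infty$. The elements in (U3) are independent and uniform. With probability bounded away from zero, the first $|\Delta/T|$ of them represent all cosets of $T/T^n$ and the next $\operatorname{rank}T$ form a basis of this vector space. This proves the claim.

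Let $U=\{u_z\}$, let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $(\Z/\ell)^r$, and let $\eta(z)$ be the sum of the coordinates of $z$, taken in $\{0,\dots,\ell-1\}$. Define a right action of $P$ on $\Omega\times\Z$ by
\[
(y,k)\cdot x=(yx,k)\quad(x\in\Omega),\qquad
(u_z,k)\cdot a_i=\bigl(u_{z+\varepsilon_i},\,k+\eta(z+\varepsilon_i)-\eta(z)\bigr),
\]
with $a_i$ fixing all other points. The $a_i$ act as commuting permutations of order $\ell$, and $a_{j,x}$ is supported over $Ux^{-1}$, so the relations of $P$ hold by (U1). We obtain homomorphisms $\tilde\pi\colon P\to\Z^\Omega\rtimes\Sym(\Omega)$ and $\pi\colon P\to\Sym(\Omega)$. If $e\in\Delta$ and $w\in F$ have bounded length, then reading $w$ letter by letter gives
\begin{equation}\label{local}
(u_ze,k)\cdot w=\bigl(u_{z'}e\bar w,\,k+\eta(z')-\eta(z)\bigr),\qquad z'=z+c(e,w).
\end{equation}
Outside a bounded neighborhood of $U$, such a word acts by $(y,k)\mapsto(y\bar w,k)$. By the choice of $\ell$, every $w\in E$ which is non-trivial in $G$ acts non-trivially on $\Omega$. If $\bar w\ne1$, it moves at least half of the points.

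We now show that $\pi(\Gamma)=\Alt(\Omega)$. Let $O$ be a bounded neighborhood of $U$ outside which each $s\in S^{\pm1}$ acts by $(y,k)\mapsto(y\bar s,k)$. There is a bounded $R_1$ such that, if at most $2|O|$ vertices are deleted from the Cayley graph of $\Omega$, all vertices at distance more than $R_1$ from the deleted ones remain in one component. Indeed, these graphs are uniformly quasi-isometric to discrete tori of a fixed dimension at least $2$. In such a torus, boundedly many bounded sets can be enclosed in well separated cubes of bounded size, and paths can be diverted around these cubes.

Call a point {\em remote} if its distance from $O$ exceeds $R_1$. Only boundedly many points are not remote. Deleting $O\cup\gamma^{-1}O$, where $\gamma\in\Omega$, we obtain the following.
\begin{itemize}
\item[$(*)$] If $y,\gamma y,y',\gamma y'$ are remote, then some element of $\Gamma$ takes $y$ to $y'$ and $\gamma y$ to $\gamma y'$, without changing their $\Z$-coordinates.
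\end{itemize}
By (\ref{local}), every point can be moved to a remote one. So $\Gamma$ is transitive on $\Omega$.

Choose $t\in\Delta$ of bounded length so that all points of $Y^*=\{u_zft: z\in(\Z/\ell)^r,\ f\in Y\}$ are remote. Let $\beta'$ and $v_f'$ be fixed words representing $g^{-1}\beta g$ and $g^{-1}v_fg$, where $g\in G$ and $\bar g=t$. By (\ref{cocycle}) and (\ref{local}), the support of $\beta'$ in $\Omega$ is $Y^*$, and $\beta'$ cyclically permutes the points $y_j=u_{jb}t$, $j\in\Z/\ell$.

Let $\sim$ be a $\Gamma$-invariant equivalence relation on $\Omega$ whose classes are not singletons. Let $H$ be the set of $\gamma\in\Omega$ such that $y\sim\gamma y$ whenever $y$ and $\gamma y$ are remote. By $(*)$, it is enough to check this for one such $y$. Since almost all points are remote, $H$ is a subgroup.

Suppose that the class of every $y_j$ is contained in $Y^*$. Then $u_0t\sim u_zft$ for some $(z,f)\ne(0,1)$. If $z=0$, apply $v_f'$ to both points. In either case we get $u_{z_1}t\sim u_{z_2}ft$ with $z_1\ne z_2$, so $\gamma=u_{z_2}fu_{z_1}^{-1}\in H$. Choose $j$ with $jb\ne z_1,z_2$. By (U2), the point $\gamma y_j$ is remote and lies outside $Y^*$. But it is equivalent to $y_j$, a contradiction.

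Hence the class of some $y_j$ contains a fixed point of $\beta'$. This class is then $\beta'$-invariant and contains all the $y_j$. By (U3), $H=\Omega$. So one class contains all remote points, and by transitivity it is $\Omega$. Thus $\pi(\Gamma)$ is primitive. It is perfect and $|Y^*|$ is bounded, so $\pi(\Gamma)=\Alt(\Omega)$ for large $n$ by Theorem \ref{finite}(a). We fix such an $n$, with $|\Omega|\ge8$.

We record two more facts. First, $\tilde\pi(\beta')$ has order $\ell$, by (\ref{local}). Second, $\tilde\pi(\Gamma)$ is infinite: $\beta'$ takes $(y_0,0)$ to $(y_1,\eta(b))$, which can be moved to $(y_0,\eta(b))$ by $(*)$, and $\eta(b)>0$.

\medskip\noindent{\em Step 3: a tame complex.}
Abelianizing $A$ maps $P$ onto $\Z^r\wr\Omega$ and $\Gamma$ onto the torsion-free group $B_n$. Let $Z$ be the base group, written additively. If $x\in\Omega$ has order $k>1$, the $k$th powers of the elements of $B_n$ over $x$ form a coset of a subgroup of $Z$, and this coset does not contain $0$. Choose $N_0\ge1$ so that $N_0Z$ misses all of these finitely many cosets. Then the subgroup generated by $B_n$ and $N_0Z$ is torsion-free. Its preimage $P_1$ is a torsion-free subgroup of finite index in $P$, containing $\Gamma$ and $[A,A]A^{N_0}$.

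Let $\tilde X$ be the universal cover of the Salvetti complex of $A$. The group $P$ acts on it on the left with finite stabilizers, $\Omega$ fixing a vertex $o$. So $P_1$ acts freely. Put $K=P_1\cap\ker\pi$, $X=K\backslash\tilde X$ and $N=\ell N_0[P_1:K]$. We will color $X$ so that it is $N$-tame.

The edges of $\tilde X$ are in bijection with the symbols $(g;i)$, where $g\in P$ and $(g;i)$ runs from $go$ to $ga_io$. Let $\Lambda_i$ be the set of pairs $(j,x)\ne(i,1)$ with $|x|\le R$, and let $A_i=\langle a_{j,x}:(j,x)\in\Lambda_i\rangle$. The edges parallel to $(g;i)$ are the $(gh;i)$ with $h\in A_i$. Their hyperplane has stabilizer $gA_ig^{-1}$ and is a copy of the universal cover of the Salvetti complex of $A_i$. Its edges with label $(j,x)\in\Lambda_i$ correspond to the edges $(ghx;j)$ of $\tilde X$.

Let $D$ be generated by the $\pi(a_{j,x})$ with $|x|\le2R$. It moves only boundedly many points. Evaluating at a suitable point, we see that for $x,y\in\Omega$,
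\begin{equation}\label{double}
\pi(x)\in D\pi(y)D\quad\text{implies}\quad x=y.
\end{equation}
Give $(g;i)$ the color $(\pi(g)D,i)$. This coloring descends to $X$ and is constant on parallel edges. By (\ref{double}), adjacent sides $(g;i)$ and $(gx;j)$ of a square have different colors.

Since $\pi(x^{-1}A_ix)\le D$ for $|x|\le R$, all edges with label $(j,x)$ in the hyperplane dual to $(g;i)$ have the color $(\pi(gx)D,j)$. By (\ref{double}), distinct labels give distinct colors. Suppose the colors of two labels $(j,x)$ and $(j',x')$ cross, say in a square with sides $(g';j)$ and $(g'y;j')$, where $|y|\le R$. Then $\pi(y)\in D\pi(x^{-1}x')D$, so $x^{-1}x'=y$ and the generators $a_{j,x}$ and $a_{j',x'}$ commute.

So the corresponding hyperplane $W$ of $X$ has $A_W=A_i$, and it covers $\Sigma_W$ with fundamental group $A_i\cap g^{-1}Kg$. This group contains $[A_i,A_i]A_i^N$, because $\pi(A_i)$ is an elementary abelian $\ell$-group and $P_1$ contains the normal subgroup $[A,A]A^{N_0}$ of $P$. Thus $X$ is $N$-tame. Fix $m$ as in Lemma \ref{torsionfree}.

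\medskip\noindent{\em Step 4: the group $G'$.}
Let $K^*=K_m\cap\ker\tilde\pi$. We first check that $L_m\le K^*$. Put $\theta(u_z,i)=\eta(z+\varepsilon_i)-\eta(z)$, and $\theta(y,i)=0$ for $y\notin U$. For $g\in K$, the $y$-coordinate of $\tilde\pi(g)\in\Z^\Omega$ is the signed sum, along a path from $o$ to $go$, of the $K$-invariant function $(g';i)\mapsto\theta(y\cdot g',i)$. This function is constant on parallel edges. Indeed, $a_{j,x}$ fixes $U$ pointwise when $0<|x|\le R$, and $\theta(u_z,i)$ depends only on the $i$th coordinate of $z$. So $\tilde\pi$ vanishes on $L_0$, which contains $L_m$.

Define $\Delta'=\Gamma/(\Gamma\cap K^*)$ and $T'=(\Gamma\cap K_m)/(\Gamma\cap K^*)$. Then $\Delta'$ is infinite, $T'$ is normal of finite index, and $\tilde\pi$ embeds $T'$ in $\Z^\Omega$. Let $\Xi$ be the set of hyperplanes of $K^*\backslash\tilde X$. Since each $\tilde\pi(A_i)$ is finite, $\Delta'$ acts on $\Xi$ with finite stabilizers. For $g\in\Gamma$, let $\chi(g)\in\Z[\Xi]$ be the signed sum of the hyperplanes crossed by a path from $o$ to $go$. Then $\chi(gh)=\chi(g)+g\chi(h)$, so $\chi$ defines a homomorphism $\Gamma\to\Z[\Xi]\rtimes\Delta'$. Let $G'$ be its image. It is perfect and satisfies (i).

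As $\Gamma$ is finitely generated, $\chi(\Gamma)$ is supported on finitely many orbits $\Delta'/\Phi_1,\dots,\Delta'/\Phi_{r'}$. Embed $\Z[\Delta'/\Phi_i]$ in $\Z\Delta'$ by sending each coset to the sum of its elements. This realizes $G'$ as a subgroup of $\Z^{r'}\wr\Delta'$. Let $V'$ be the kernel of $G'\to\Delta'$, and $B'$ the image of $G'$ in $\Z^{r'}\wr(\Delta'/T')$.

Suppose $g\in\Gamma$ is trivial in $B'$. Then $g\in K_m$, and $\chi(g)$ has sum zero on each $T'$-orbit in $\Xi$, hence on each $K_m$-orbit. This says that $g\in L_m$. So $B'$ maps onto the torsion-free group $\Gamma/(\Gamma\cap L_m)$. Since $L_m\le K^*$, the kernel of this map lies in the base group, and the kernel of $G'\to B'$ lies in $V'$. This proves (A2). In particular $G'$ is torsion-free. But $\beta'$ has finite order greater than $1$ in $\Delta'$, so $V'\ne1$. Thus $G'$ is admissible.

The kernel of $G'\to\Alt(\Omega)$ is solvable, since $V'$, $T'$ and $K/K_m$ are. If $w$ has non-trivial image in $\Alt(\Omega)$, the quotient of $G'$ by the normal closure of $w$ is therefore solvable and perfect, so it is trivial. Also, $\Delta'$ acts on $T'\le\Z^\Omega$ through the simple group $\Alt(\Omega)$. This action is non-trivial, because by Schur's theorem a perfect group whose center has finite index is finite. So $w$ does not centralize $T'$. This proves (ii).

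\medskip\noindent{\em Step 5: the uniform bound.}
Let $w$ be as in (iii), so that it moves at least half of $\Omega$, and let $d=|S|$. Call a quotient of $G'$ {\em $k$-covered} if each of its elements is a product of at most $k$ conjugates of $w^{\pm1}$.

Suppose $H$ is a quotient of $G'$ with an abelian normal subgroup $J$, and $H/[J,H]$ is $k$-covered. Then $H$ is $(2d+1)k$-covered. Indeed, every element of $[J,H]$ has the form $\prod_{s\in S}[x_s,s]$ with $x_s\in J$. The commutator $[x_s,s]$ depends only on $s$ modulo $J$, so it is a product of at most $2k$ conjugates of $w^{\pm1}$.

The group $H_2(\Delta';\Q)$ is the space of coinvariants of $\Alt(\Omega)$ in $\bigwedge^2(T'\otimes\Q)$, which is a direct summand of $\bigwedge^2\Q^\Omega$. It vanishes by $2$-transitivity, so $H_2(\Delta';\Z)$ is finite. As $G'$ is perfect, $V'/[V',G']$ is a quotient of $H_2(\Delta';\Z)$. Hence $H=G'/[V',G']$ has an abelian normal subgroup $J$ of finite index, and $Q=H/[J,H]$ is finite by Schur's theorem. By two applications of the previous paragraph, it suffices to show that $Q$ is $k$-covered with $k$ bounded in terms of $d$.

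The group $Q$ is perfect and maps onto $\Alt(\Omega)$ with solvable kernel $Q_0$. A permutation moving $q\ge|\Omega|/2$ points has at least $q!/(2q^{q/2})$ conjugates under $\Alt(\Omega)$. So by Theorem \ref{finite}(b), $Q/Q_0$ is $k_0$-covered for an absolute constant $k_0$. Apply Theorem \ref{finite}(c) to $d$ elements which generate $Q$ modulo $Q_0$ and are products of at most $k_0$ conjugates of $w^{\pm1}$. This gives the required bound for the elements of $[Q_0,Q]$. Finally, $Q/[Q_0,Q]$ is a perfect central extension of $\Alt(\Omega)$, so its order is at most $2|\Alt(\Omega)|$. It is normally generated by $w$, so more than half of its elements are products of at most $k_0+1$ conjugates of $w^{\pm1}$. Hence it is $(2k_0+2)$-covered. This proves (iii).
\end{proof}

We can now assemble the group.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{start}, there is an admissible quotient $G_1$ of a free group $F$ on a finite set $S$. We choose integers $k_1<k_2<\cdots$ inductively, and let $G_{j+1}$ be the group given by Lemma \ref{step} for $G_j$ and the set of all words of length at most $k_j$. By (i) and (ii), the groups $G_j,G_{j+1},\dots$ all have the same relations of length at most $k_j$.

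We impose two conditions on $k_j$. First, $G_j$ is amenable, so it has a non-empty finite subset $\mathcal F$ with $|\mathcal Fs\setminus\mathcal F|\le|\mathcal F|/j$ for all $s\in S$. We take $k_j$ so large that every quotient of $F$ with the same relations of length at most $k_j$ has such a subset. Second, let $j\ge3$, and let $w,w'$ be words of length at most $k_{j-2}$ with $w\ne1$ in $G_{j-2}$. By (ii) for $G_{j-2}$ and (iii) for $G_{j-1}$, some relation of $G_j$ expresses $w'$ as a product of at most $C$ conjugates of $w^{\pm1}$. We fix one such relation for each pair $w,w'$ and take $k_j$ larger than their lengths.

Let $G$ be the limit of the $G_j$, that is, the quotient of $F$ by the words which are trivial in $G_j$ for all large $j$. It is non-trivial and torsion-free because every $G_j$ is, so it is infinite. It is amenable by the first condition and F\o lner's criterion. By the second condition, every element of $G$ is a product of at most $C$ conjugates of $g^{\pm1}$ for any $g\ne1$. Finally, each $G_j$ is a limit of torsion-free virtually abelian groups, and therefore so is $G$.
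\end{proof}

\end{document}
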